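# Separation cutoff for spin systems at high temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider continuous time spin systems on $n$ sites whose rates are small perturbations of those of independent resampling. The geometry is arbitrary, and neither monotonicity nor reversibility is assumed. We prove that every such system has cutoff in separation distance, from every initial configuration, with a window of order 1. The cutoff occurs when the total variation distances of the one-site marginals from equilibrium add up to 1. This covers Glauber dynamics for the Ising, Potts and spin glass models on every graph of maximum degree $\Delta$, at inverse temperature below a constant multiple of $1/\Delta$. For these dynamics the worst-case separation time is twice the mixing time, up to an additive constant. We also show that Dobrushin's condition alone does not suffice: there is an attractive Glauber dynamics with arbitrarily small Dobrushin coefficient whose separation distance from the all-plus state stalls strictly between 0 and 1.

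## 1. Introduction

Let $V$ be a set of $n$ sites and let $Q$ be a finite set of at least two spins. We study the continuous time Markov chain on $Q^V$ in which, when the configuration is $\sigma$, the spin at $v$ is replaced by $a\in Q$ at rate
$$p_v(a)\bigl(1+\varphi_{v,a}(\sigma)\bigr).\tag{1.1}$$
Here $p_v$ is a probability distribution on $Q$. When the functions $\varphi_{v,a}$ vanish, the sites are resampled independently at rate 1.

Given $p>0$, $r\ge1$ and $\kappa\in(0,1)$, call the system *$(p,r,\kappa)$-weak* if two conditions hold. First, $p_v(a)\ge p$ for all $v$ and $a$. Second, we can write $\varphi_{v,a}=\sum_{S\ni v}\varphi_{v,a,S}$, where $\varphi_{v,a,S}$ depends only on the spins in $S\subseteq V$, $|\varphi_{v,a,S}|\le\epsilon(v,S)$, and
$$\sum_{S\ni u}r^{|S|}\sum_{v\in S}\epsilon(v,S)\le\kappa\qquad\text{for every }u\in V.\tag{1.2}$$
The rates are then positive, so there is a unique stationary distribution $\pi$.

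Write $P_t$ for the transition matrix. The *separation distance* from $x\in Q^V$ is
$$s_x(t):=1-\min_y\frac{P_t(x,y)}{\pi(y)},$$
and we put $s(t):=\max_xs_x(t)$. Aldous and Diaconis [1] identified $s_x$ with the tail of the fastest strong stationary time from $x$. It therefore measures the time needed to produce an exact sample from $\pi$.

We will compare separation with a much simpler quantity. Let $\mu^{(v)}$ denote the marginal at $v$ of a measure $\mu$, and set
$$m_x(t):=\sum_{v\in V}\bigl\|P_t(x,\cdot)^{(v)}-\pi^{(v)}\bigr\|_{\rm TV},\qquad t_x:=\sup\{t\ge0:m_x(t)\ge1\},\qquad t_*:=\max_xt_x .$$
As usual, $t_{\rm mix}$ denotes the worst-case total variation mixing time. Our main result is as follows.

**Theorem 1.** *For every $p>0$ there are $r$ and $\kappa$ with the following property. Take any sequence of $(p,r,\kappa)$-weak systems with $n\to\infty$, and any initial configurations $x=x_n$. Then $t_x$ is of order $\log n$, and*
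$$\lim_{\alpha\to\infty}\liminf_{n\to\infty}s_x(t_x-\alpha)=1,\qquad \lim_{\alpha\to\infty}\limsup_{n\to\infty}s_x(t_x+\alpha)=0.\tag{1.3}$$
*The same limits hold with $s$ and $t_*$ in place of $s_x$ and $t_x$. If the systems are reversible, then*
$$t_*=2t_{\rm mix}+O(1).\tag{1.4}$$

**Remark.** The proof also shows that the uniform distance $\max_y|P_t(x,y)/\pi(y)-1|$ falls from $\infty$ to $0$ in the same window.

The principal example is the heat-bath Glauber dynamics, in which each site is resampled at rate 1 from its conditional law under
$$\pi(\sigma)\propto\prod_vp_v(\sigma_v)\,\exp\Bigl(\sum_{\{u,v\}}J_{uv}(\sigma_u,\sigma_v)\Bigr).\tag{1.5}$$
We check in Section 2 that Theorem 1 applies whenever $p_v\ge p$ and
$$\max_v\sum_{u\ne v}\max|J_{uv}|\le\beta_0,\tag{1.6}$$
where $\beta_0>0$ depends only on $p$. The couplings may have either sign, and the degrees may be unbounded.

Cutoff in total variation for such dynamics has been studied extensively. Lubetzky and Sly proved it for the Ising model on tori [12, 14], for a class of spin systems on graphs of subexponential growth [13], and for the ferromagnetic Ising model on every graph of maximum degree $\Delta$ at inverse temperature below $c/\Delta$ [15]. Sly and Yang [20] recently obtained a window of order 1 for the high temperature Potts model on tori. Pedrotti and Salez [18, 19] have given general criteria. For reversible chains, worst-case cutoff in the uniform distance was characterized by Chen and Saloff-Coste [3].

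These results leave open whether there is cutoff in separation. For a reversible chain, total variation cutoff only confines the fall of $s(t)$ to the interval between roughly $t_{\rm mix}$ and $2t_{\rm mix}$. Hermon, Lacoin and Peres [8] showed that neither kind of cutoff implies the other. Separation cutoff is understood for birth and death chains started at an endpoint [4]. It has also been proved for other models with special structure, such as adjacent transpositions [10] and Brownian motion on spheres [2]. We know of no earlier result for interacting spin systems on general graphs.

Theorem 1 settles the question in a temperature range of the same form as that of [15], without monotonicity and from every starting point. Our constant $\beta_0$ is small. We do not reach the critical temperature, and models with hard constraints are not covered.

It is natural to ask whether (1.2) can be replaced by Dobrushin's condition, which bounds only the effect of changing one spin. It cannot, even for a reversible attractive system whose updates are nearly fair coin tosses. Let $+$ denote the all-plus configuration.

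**Theorem 2.** *For every $\delta\in(0,1)$ there are $0<\gamma_1<\gamma_2$, $s_0\in(0,1)$ and, for all large even $n$, a measure on $\{-1,1\}^{2n}$ whose heat-bath dynamics has the following properties.*

(i) *It is attractive, and all update probabilities lie in $[\frac12-\delta,\frac12+\delta]$. Flipping one spin changes the update probability at any other site by at most $\delta/(2n)$.*

(ii) *For every $\gamma\in(\gamma_1,\gamma_2)$, we have $s_+(\gamma\log n)\to s_0$.*

By path coupling, these chains have spectral gap at least $1-\delta$. Diaconis and Saloff-Coste [4] proved that a birth and death chain started at an endpoint has separation cutoff exactly when the product of its gap and its separation time diverges. Theorem 2 shows that this criterion does not extend to attractive spin systems started from an extremal state. This is the starting state used in Fill's exact sampling algorithm [7].

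The difficulty in Theorem 1 is the first limit in (1.3). We must find a configuration whose probability is much too small, long after the chain has mixed in total variation. To do so, we expand $\log(P_t(x,\cdot)/\pi)$ into terms indexed by sets of sites. We prove that the one-site terms dominate all the others combined, however small they become. Minimizing them site by site then gives the required configuration.

This argument has several antecedents. Summable expansions for spin dynamics go back to Holley and Stroock [9]. That weakly interacting dynamics produce Gibbs measures was shown on lattices in [6, 16], and Lemma 4 is a version of this fact for arbitrary geometry. The idea that one-site modes decay more slowly than all others underlies the spectral analysis of Minlos [17]. We give direct proofs of the statements we need.

Section 2 collects definitions and standard facts. In Section 3 we prove Theorem 3, a nonasymptotic form of Theorem 1. Section 4 contains the construction for Theorem 2.

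## 2. Background

For an irreducible chain, let
$$d(t):=\max_x\|P_t(x,\cdot)-\pi\|_{\rm TV},\qquad t_{\rm mix}:=\inf\{t:d(t)\le1/4\}.$$
The functions $d$, $s_x$ and $s$ are nonincreasing. When $t_x\to\infty$, the limits (1.3) are what is meant by *separation cutoff at $t_x$ with a window of order 1*.

If the chain is reversible, then
$$\frac{P_{2t}(x,y)}{\pi(y)}=\sum_z\frac{P_t(x,z)P_t(y,z)}{\pi(z)}.$$
The Cauchy–Schwarz inequality gives two standard consequences (see [11]):
$$1-s(2t)\ge(1-2d(t))^2\qquad\text{if }d(t)\le\tfrac12,\tag{2.1}$$
$$4d(t)^2\le\max_x\frac{P_{2t}(x,x)}{\pi(x)}-1.\tag{2.2}$$

A heat-bath dynamics on $\{-1,1\}^V$ is *attractive* if the probability of updating a spin to $1$ increases with the other spins. In that case $P_t(y,+)$ increases with $y$. Writing $-$ for the all-minus configuration, reversibility then gives
$$1-s_+(t)=\frac{P_t(+,-)}{\pi(-)}\le1.\tag{2.3}$$

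We now verify the claim about (1.6). Let $j_{uv}:=\max|J_{uv}|$ and $X_a:=\sum_{u\ne v}J_{uv}(\sigma_u,a)$. The heat-bath dynamics for (1.5) has the form (1.1) with
$$1+\varphi_{v,a}=\frac{e^{X_a}}{1+\sum_bp_v(b)(e^{X_b}-1)} .$$
Expand $\varphi_{v,a}$ as a power series in the $J_{uv}$. Assign a monomial involving the sites $u_1,\dots,u_k$ to the set $S=\{v,u_1,\dots,u_k\}$. The series is majorized by $F(\sum_uj_{uv})$, where
$$F(z):=\frac{e^z}{2-e^z}-1.$$

Suppose that $r\beta_0<\log2$. The terms with $v=u$ in (1.2) contribute at most $rF(r\beta_0)$. Each $v\ne u$ contributes at most $r^2j_{uv}F'(r\beta_0)$. The total is at most $rF(r\beta_0)+r^2\beta_0F'(r\beta_0)$, which is below $\kappa$ when $\beta_0$ is small enough.

## 3. Proof of Theorem 1

We will prove the following estimates, which hold for each individual system.

**Theorem 3.** *Fix $p\in(0,\frac12]$ and $\delta\in(0,\frac13]$. There are positive constants $r,\kappa,t_0,c,C$, depending only on $p$ and $\delta$, such that the following hold for every $(p,r,\kappa)$-weak system, every $x$ and every $t\ge t_0$.*

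(i) *We have $cne^{-(1+\delta)t}\le m_x(t)\le Cne^{-(1-\delta)t}$. Moreover, for all $\alpha\ge0$,*
$$m_x(t+\alpha)\le Ce^{-(1-\delta)\alpha}m_x(t).\tag{3.1}$$

(ii) *Both of the numbers*
$$-\min_y\log\frac{P_t(x,y)}{\pi(y)}\qquad\text{and}\qquad\max_y\log\frac{P_t(x,y)}{\pi(y)}$$
*lie between $\frac p8m_x(t)$ and $\frac{24}{p^2}m_x(t)$.*

To deduce Theorem 1, take $\delta=1/3$. By (i), for large $n$ the time $t_x$ is of order $\log n$ and $m_x(t_x)=1$. Apply (3.1) at $t=t_x$ and at $t=t_x-\alpha$, and then apply (ii). This gives
$$s_x(t_x+\alpha)\le C'e^{-2\alpha/3},\qquad s_x(t_x-\alpha)\ge1-\exp\bigl(-c'e^{2\alpha/3}\bigr).$$
The first bound holds for all $\alpha\ge0$, and the second for $0\le\alpha\le t_x-t_0$. The constants do not depend on $x$, so (1.3) and its worst-case version follow.

In the reversible case, (2.1) gives $s(2t_{\rm mix})\le3/4$, and hence $2t_{\rm mix}\ge t_*-O(1)$. Conversely, if $2t=t_*+\alpha$ with $\alpha$ a large constant, then (3.1) and (ii) bound the right side of (2.2) by $1/4$. Thus $2t_{\rm mix}\le t_*+O(1)$, which proves (1.4).

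For the rest of this section, fix $x$ and write $\mu_t:=P_t(x,\cdot)$. We choose the constants as follows:
$$\rho:=\max\Bigl\{\frac{24}{p^2},\frac3\delta\Bigr\},\quad r:=1+2\rho,\quad t_0:=\log\Bigl(1+\frac{16\rho^2}p\Bigr),\quad \xi:=e^{-t_0},\quad\kappa:=\frac{p\,\xi}{20\rho}.\tag{3.2}$$
In particular, $\rho\ge96$ and $\kappa\le\xi\le p/(16\rho^2)$.

### 3.1. Expansion around the initial configuration

Let $\sigma^{v,b}$ be the configuration obtained from $\sigma$ by setting the spin at $v$ to $b$. Put $\nabla_{v,b}f(\sigma):=f(\sigma^{v,b})-f(\sigma)$, and write $|f|$ for the supremum norm of $f$.

For $S\subseteq V$, let $\mathcal F_S$ be the space of functions that depend only on the spins in $S$ and vanish whenever $\sigma_v=x_v$ for some $v\in S$. Thus $\mathcal F_\varnothing$ consists of the constants. Every $f:Q^V\to\mathbb R$ has a unique expansion $f=\sum_Sf_S$ with $f_S\in\mathcal F_S$. It is given by
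$$f_S=\prod_{v\in S}(I-K_v)\prod_{v\notin S}K_v\,f,\qquad K_vf(\sigma):=f(\sigma^{v,x_v}).\tag{3.3}$$
Define
$$\|f\|:=\sum_S\rho^{|S|}|f_S|,\qquad\|f\|_u:=\sum_{S\ni u}\rho^{|S|}|f_S|,\qquad D_u(f):=\sum_{S\ni u}|S|\rho^{|S|}|f_S| .$$
Since $\mathcal F_S\mathcal F_{S'}\subseteq\mathcal F_{S\cup S'}$, we have
$$\|fg\|\le\|f\|\,\|g\|,\qquad\|fg\|_u\le\|f\|_u\|g\|+\|f\|\,\|g\|_u.\tag{3.4}$$
If $v\in S$, then $\sigma\mapsto f_S(\sigma^{v,b})$ belongs to $\mathcal F_{S\setminus\{v\}}$. It follows that
$$\|\nabla_{v,b}f\|\le2\|f\|_v,\qquad\sum_v\max_b\|\nabla_{v,b}f\|_u\le2D_u(f).\tag{3.5}$$

Suppose that $f$ depends only on the spins in $S$. Then (3.3) gives $\|f\|\le(1+2\rho)^{|S|}|f|$, and $\|f\|_u=0$ for $u\notin S$. Hence (1.2) implies
$$\|\varphi_{v,b}\|\le\kappa,\qquad\sum_v\max_b\|\varphi_{v,b}\|_u\le\kappa.\tag{3.6}$$
The same bounds hold, for the same reason, for
$$\tilde\varphi_{v,b}(\sigma):=\varphi_{v,\sigma_v}(\sigma^{v,b}).$$

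We will twice use the following observation. Suppose that $f$ depends smoothly on $t$ and $\partial_tf=-a(t)f+e$, with $a(t)$ a scalar. An integrating factor shows that $|f|$ is locally Lipschitz in $t$ and that, for almost every $t$,
$$-|e|\le\frac d{dt}|f|+a(t)|f|\le|e|.\tag{3.7}$$

### 3.2. Comparison with independent sites

Let $\nu_t$ be the product of the measures
$$\nu_{t,v}:=e^{-t}\mathbf 1_{\{x_v\}}+(1-e^{-t})p_v .$$
This is the law at time $t$ in the absence of interaction. Put $H_t:=\log(\mu_t/\nu_t)$ for $0<t\le\infty$, where $\mu_\infty=\pi$.

**Lemma 4.** *For all $u\in V$ and $0<t\le\infty$, we have $\|H_t\|_u\le\xi$.*

*Proof.* To avoid the singularity at time 0, fix $\tau>0$ and start the chain at time $\tau$ with law $\nu_\tau$. Let $H$ be the logarithm of the density of its law at time $t\ge\tau$ with respect to $\nu_t$. Then $H=0$ at time $\tau$. It is enough to prove $\|H\|_u\le\xi$, since we may afterwards let $\tau\downarrow0$ and then $t\to\infty$.

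Set $g_v(\sigma):=p_v(\sigma_v)/\nu_{t,v}(\sigma_v)$, so that $\partial_t\log\nu_t=\sum_v(g_v-1)$. The forward equation becomes
$$\partial_tH=\sum_vg_v\sum_b\nu_{t,v}(b)\nabla_{v,b}H+\mathcal R,\tag{3.8}$$
where
$$\mathcal R:=\sum_v\Bigl[g_v\sum_b\nu_{t,v}(b)R_{v,b}-\sum_bp_v(b)\varphi_{v,b}\Bigr],$$
$$R_{v,b}:=(1+\tilde\varphi_{v,b})e^{\nabla_{v,b}H}-1-\nabla_{v,b}H .$$
When $\sigma_v\ne x_v$, the function $g_v$ equals $\omega:=(1-e^{-t})^{-1}\ge1$. When $\sigma_v=x_v$, it equals some $g_v^0\in(0,1]$. Therefore
$$\|g_v\|\le\rho\omega,\qquad\|g_v\|_u\le\rho\omega\mathbf 1\{u=v\}.\tag{3.9}$$

We first examine the linear part of (3.8). Let $f\in\mathcal F_S$. Only the sites $v\in S$ act on $f$. For such a site, put $\bar f(\sigma):=\sum_b\nu_{t,v}(b)f(\sigma^{v,b})$. Then $\bar f\in\mathcal F_{S\setminus\{v\}}$. The term $b=x_v$ vanishes, so $|\bar f|\le(1-p)|f|/\omega$. We have
$$g_v(\bar f-f)=-\omega f+(\omega-g_v^0)\mathbf 1\{\sigma_v\ne x_v\}\bar f+g_v^0\bar f .$$
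The second term on the right lies in $\mathcal F_S$ and is bounded by $(1-p)|f|$. The third lies in $\mathcal F_{S\setminus\{v\}}$ and is bounded by $|f|$.

Apply this to each $H_S$, and use (3.7) together with $1/\rho\le p/2$. We obtain
$$\frac d{dt}\|H\|_u\le-\Bigl(\omega-1+p-\frac1\rho\Bigr)D_u(H)+\|\mathcal R\|_u\le-\frac{p\omega}2D_u(H)+\|\mathcal R\|_u.\tag{3.10}$$

We next bound $\mathcal R$, assuming that $\max_v\|H\|_v\le\eta:=p/(64\rho)$. Note that $\kappa\le\xi<\eta$. With $X:=\nabla_{v,b}H$, we have $\|X\|\le2\eta$ and
$$R_{v,b}=\tilde\varphi_{v,b}e^X+(e^X-1-X).$$
Expanding the exponential and using (3.4)–(3.6) gives
$$\|R_{v,b}\|\le2\kappa+4\eta\|H\|_v,\qquad\|R_{v,b}\|_u\le2\|\tilde\varphi_{v,b}\|_u+(2\kappa+4\eta)\|X\|_u .$$
Summing over $v$ with the help of (3.5), (3.6) and (3.9), we find
$$\begin{aligned}\|\mathcal R\|_u&\le\rho\omega\bigl[2\kappa+(4\kappa+8\eta)D_u(H)\bigr]+\rho\omega\bigl[2\kappa+4\eta\|H\|_u\bigr]+\kappa\\&\le\rho\omega\bigl[5\kappa+16\eta D_u(H)\bigr].\end{aligned}$$
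Now $16\rho\eta=p/4$ and $5\rho\kappa=p\xi/4$. Since $D_u(H)\ge\|H\|_u$, inequality (3.10) yields
$$\frac d{dt}\|H\|_u\le\frac{p\omega}4\bigl(\xi-\|H\|_u\bigr).$$
Thus every $\|H\|_u$ stays at most $\xi$ for as long as $\max_v\|H\|_v\le\eta$. Because $\xi<\eta$, continuity shows that this remains true for all $t\ge\tau$. ∎

### 3.3. The one-site terms dominate

We turn to $G_t:=\log(\mu_t/\pi)$, often omitting the subscript $t$. Define
$$N_1(t):=\rho\sum_v|G_{\{v\}}|,\qquad N_2(t):=\sum_{|S|\ge2}\rho^{|S|}|G_S| .$$

**Lemma 5.** *For $t\ge t_0$ and $\alpha\ge0$, we have $\max_v\|G_t\|_v\le1/(8\rho)$ and*
$$N_1(t)-N_2(t)\ge ne^{-(1+\delta)t},\tag{3.11}$$
$$(N_1+N_2)(t+\alpha)\le e^{-(1-\delta)\alpha}(N_1+N_2)(t).\tag{3.12}$$

*Proof.* Up to an additive constant,
$$G_t=H_t-H_\infty-\sum_v\ell_v(t)\mathbf 1\{\sigma_v\ne x_v\},\qquad\ell_v(t):=\log\Bigl(1+\frac1{(e^t-1)p_v(x_v)}\Bigr).$$
Here $e^{-t}\le\ell_v(t)\le1/(p(e^t-1))$. By Lemma 4 and (3.2), for $t\ge t_0$,
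$$\|G_t\|_v\le\frac1{16\rho}+2\xi\le\frac1{8\rho}.$$
The nonconstant terms of $H_t-H_\infty$ have total norm at most $2n\xi$. Hence
$$N_1(t_0)-N_2(t_0)\ge n(\rho e^{-t_0}-2\xi)\ge ne^{-t_0}.\tag{3.13}$$

The density $e^{G}$ evolves under the generator of the time reversal of the stationary chain. That chain jumps from $\sigma$ to $\sigma^{v,b}$ at rate
$$\frac{\pi(\sigma^{v,b})}{\pi(\sigma)}\,p_v(\sigma_v)(1+\tilde\varphi_{v,b})=p_v(b)(1+\tilde\varphi_{v,b})e^{\nabla_{v,b}H_\infty}.$$
Let $\Phi$ be the entire function $\Phi(z):=(e^z-1)/z$. Then
$$\partial_tG=\sum_v\sum_bp_v(b)(1+\psi_{v,b})\nabla_{v,b}G,\tag{3.14}$$
where
$$1+\psi_{v,b}:=(1+\tilde\varphi_{v,b})\,e^{\nabla_{v,b}H_\infty}\,\Phi(\nabla_{v,b}G).$$
For $t\ge t_0$, the bounds (3.4)–(3.6) and Lemma 4 give
$$\|\psi_{v,b}\|\le\exp\Bigl(\kappa+2\xi+\frac1{4\rho}\Bigr)-1\le\frac1\rho .$$

For $v\in S$, the function $\sum_bp_v(b)\nabla_{v,b}G_S$ is $-G_S$ plus an element of $\mathcal F_{S\setminus\{v\}}$ bounded by $|G_S|$. Put
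$$D:=\sum_S|S|\rho^{|S|}|G_S|=\sum_v\|G\|_v .$$
Then (3.14) takes the form
$$\partial_tG_S=-|S|\,G_S+E_S,\qquad\|E\|\le\frac D\rho+\frac{2D}\rho\le\delta D.\tag{3.15}$$
The error here is proportional to $D$, with no additive term. This is what allows us to follow $G$ for arbitrarily long times.

Write $D=N_1+D_2$, where $D_2\ge2N_2$. By (3.7) and (3.15), for almost every $t\ge t_0$,
$$(N_1+N_2)'\le-(1-\delta)D\le-(1-\delta)(N_1+N_2).$$
This gives (3.12). In the same way,
$$(N_1-N_2)'\ge-N_1+D_2-\delta D=-(1+\delta)N_1+(1-\delta)D_2\ge-(1+\delta)(N_1-N_2).$$
The last step uses $2(1-\delta)\ge1+\delta$. Together with (3.13), this gives (3.11). ∎

### 3.4. Proof of Theorem 3

Fix $t\ge t_0$. Put
$$b_v:=|G_{\{v\}}|,\qquad B=B(t):=\sum_vb_v=\frac{N_1}\rho,\qquad z_v:=\sum_{S\ni v,\ |S|\ge2}|G_S| .$$
By (3.11) we have $N_2\le N_1$. Since $k\rho^{-k}\le2\rho^{-2}$ for $k\ge2$, it follows that
$$\sum_{|S|\ge2}|G_S|\le\frac B\rho,\qquad\sum_vz_v\le\frac{2B}\rho.\tag{3.16}$$

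For $\theta\in[0,1]$, let $\pi_\theta$ be the probability measure proportional to $\pi e^{\theta G}$. Thus $\pi_0=\pi$ and $\pi_1=\mu_t$. By Lemmas 4 and 5, changing one spin changes $H_\infty+\theta G$ by less than $\log2$. Consequently,
$$\text{every one-site conditional probability of }\pi_\theta\text{ is at least }p/2.\tag{3.17}$$
We also note that $\max G_{\{v\}}-\min G_{\{v\}}\ge b_v$, because $G_{\{v\}}$ vanishes when $\sigma_v=x_v$.

We first compare the extreme values of $G$ with $B$. Choose $y$ so that $y_v$ minimizes $G_{\{v\}}$ for each $v$. Jensen's inequality gives $\pi(G)\le0$. By (3.16) and (3.17),
$$G(y)\le G(y)-\pi(G)\le-\frac p2B+\frac{2B}\rho\le-\frac p4B .$$
If we maximize each $G_{\{v\}}$ instead and use $\mu_t(G)\ge0$, we get $\max G\ge pB/4$. Finally, $\max G-\min G\le2B+2B/\rho\le3B$. Therefore
$$\frac p4B\le-\min G\le3B,\qquad\frac p4B\le\max G\le3B.\tag{3.18}$$

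We next show that
$$\frac{p^2}8B\le m_x(t)\le2B,\tag{3.19}$$
using Dobrushin's comparison argument [5]. Let $\mu_v(\cdot\,|\sigma)$ and $\pi_v(\cdot\,|\sigma)$ be the conditional laws of the spin at $v$, given the other spins, under $\mu_t$ and $\pi$. For $f:Q\to[0,1]$, differentiation in $\theta$ gives
$$\mu_v(f|\sigma)-\pi_v(f|\sigma)=\int_0^1\operatorname{Cov}_\theta\Bigl(f,\sum_{S\ni v}G_S\Bigr)d\theta.\tag{3.20}$$
The covariance is taken under the corresponding conditional law of $\pi_\theta$. Since $|\operatorname{Cov}(f,g)|\le|g|/2$, we obtain
$$\|\mu_v(\cdot\,|\sigma)-\pi_v(\cdot\,|\sigma)\|_{\rm TV}\le\frac{b_v+z_v}2 .$$
Let $a_v\in Q$ maximize $G_{\{v\}}$. By (3.17), the covariance of $\mathbf 1_{\{a_v\}}$ and $G_{\{v\}}$ is at least $(p/2)^2b_v$. So (3.20) also gives
$$\mu_v(a_v|\sigma)-\pi_v(a_v|\sigma)\ge\frac{p^2}4b_v-\frac{z_v}2.\tag{3.21}$$

The same interpolation shows that changing $\sigma_u$, for $u\ne v$, moves $\pi_v(\cdot\,|\sigma)$ in total variation by at most
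$$C_{vu}:=\sum_{S\ni u,v}|(H_\infty)_S| .$$
By Lemma 4, $\sum_{v\ne u}C_{vu}\le\|H_\infty\|_u\le\xi$.

Choose a coupling $(\sigma,\sigma')$ of $\mu_t$ and $\pi$ that minimizes $W:=\sum_vd_v$, where $d_v:=\mathbb P(\sigma_v\ne\sigma'_v)$. Resample the two spins at $v$ from an optimal coupling of their conditional laws. The result is another coupling of $\mu_t$ and $\pi$, with the same $d_u$ for $u\ne v$. By minimality,
$$d_v\le\frac{b_v+z_v}2+\sum_{u\ne v}C_{vu}d_u .$$
Summing over $v$ and using (3.16), we get $W\le B+\xi W$. Hence $m_x(t)\le W\le2B$.

For the lower bound, use the same coupling and (3.21):
$$\begin{aligned}m_x(t)&\ge\sum_v\mathbb E\bigl[\mu_v(a_v|\sigma)-\pi_v(a_v|\sigma')\bigr]\\&\ge\frac{p^2}4B-\frac B\rho-\xi W\ \ge\ \Bigl(\frac{p^2}4-\frac3\rho\Bigr)B\ \ge\ \frac{p^2}8B .\end{aligned}$$
This proves (3.19).

Part (ii) of the theorem follows from (3.18) and (3.19). For part (i), recall that $\rho B=N_1\le N_1+N_2\le2\rho B$. By (3.19), $m_x(t)$ is therefore within constant factors of $N_1+N_2$. The lower bound on $m_x(t)$ now follows from (3.11), and (3.1) follows from (3.12). The upper bound follows from (3.1) and $m_x(t_0)\le n$. ∎

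## 4. The two-block model and the proof of Theorem 2

The example has two blocks of $n$ spins, with spin sums $M$ and $M'$. The first sum will relax slowly while it is positive, and the second while it is negative. A trajectory that travels from $+$ to $-$ in limited time must then carry the second block through equilibrium well before the first. It does not feel a penalty placed on the region that both blocks occupy in equilibrium. That penalty does, however, change the normalization of $\pi$.

Let $b:=\delta/6$, and let $n$ be even and large. Define $w$ on the even integers in $[-n,n]$ by setting $w(k)=1$ for $k\le0$ and
$$\frac{w(k+1)}{w(k-1)}=\frac{1+bk/n}{1-bk/n}\qquad\text{for odd }k\ge1 .$$
Fix a nonincreasing $C^2$ function $f$ that equals 1 on $(-\infty,1]$ and 0 on $[2,\infty)$. Put $\eta:=b/(1+|f'|^2+|f''|)$ and
$$U:=\eta\,f(M/\sqrt n)\,f(-M'/\sqrt n).$$
Define probability measures on $\{-1,1\}^{2n}$ by
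$$\pi^0\propto w(M)\,w(-M'),\qquad\pi:=\frac{\pi^0e^{-U}}{Z_n},\qquad Z_n:=\pi^0(e^{-U}).$$
Both are invariant under the map that exchanges the blocks and reverses all spins. We will prove Theorem 2 for $\pi$, with
$$\gamma_1:=\frac12+\frac1{2(1-b)},\qquad\gamma_2:=\frac1{1-b}.$$
In this section, constants may depend on $b$, $f$ and $\gamma$.

*Proof of Theorem 2.* We start with (i). An update at $v$ produces a plus with probability $(1+\tanh h_v)/2$, where
$$h_v:=\frac12\log\frac{\pi(\sigma^{v,1})}{\pi(\sigma^{v,-1})} .$$
By symmetry, we may assume that $v$ lies in the first block. With $k:=M-\sigma_v$,
$$h_v=\operatorname{artanh}\frac{bk^+}n+\frac\eta2\Bigl[f\Bigl(\frac{k-1}{\sqrt n}\Bigr)-f\Bigl(\frac{k+1}{\sqrt n}\Bigr)\Bigr]f\Bigl(-\frac{M'}{\sqrt n}\Bigr).\tag{4.1}$$
Thus $|h_v|\le3b$. Flipping one spin changes the first term by at most $4b/n$ and the second by at most $2b/n$. This gives the numerical bounds in (i).

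The field (4.1) is nondecreasing in $M'$. When $k$ increases by 2, its second term can change only if $k+3>\sqrt n$. In that range the first term increases by at least $2b/n$. So $h_v$ is also nondecreasing in $k$, and the dynamics is attractive.

For (ii), fix $\gamma\in(\gamma_1,\gamma_2)$ and let $T:=\gamma\log n$. Let $\mathbb P$ and $\mathbb P^0$ be the laws on $[0,T]$ of the heat-bath chains $(X_t)$ for $\pi$ and $\pi^0$, both started from $+$. Under $\mathbb P^0$ the two blocks are independent. Let $\mathcal A$ be the event that the path visits the set
$$\{M\le3\sqrt n,\ M'\ge-3\sqrt n\}.$$
Outside this set the two chains have the same rates.

We need three facts about the independent blocks:
$$Z_n\to Z\in(0,1),\qquad\frac{\mathbb P^0(X_T=-)}{\pi^0(-)}\to1,\qquad\frac{\mathbb P^0(\mathcal A,\ X_T=-)}{\pi^0(-)}\le2e^{-n^c}.\tag{4.2}$$
They follow from Lemma 6 below. The first two are immediate from its parts (a) and (b).

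For the third, note that on $\mathcal A$ either $M_t\le3\sqrt n$ for some $t\le T/2$, or $M'_t\ge-3\sqrt n$ for some $t\ge T/2$. The first case is covered by part (c), since the other block contributes a factor of at most 1 by part (b). Reversing time, exchanging the blocks and reversing all spins turns the second case into the first.

We now bound the likelihood ratio $L:=d\mathbb P/d\mathbb P^0$ on paths from $+$ to $-$. It is the product of the ratios of the jump rates along the path, multiplied by the exponential of minus the integrated difference of the total jump rates.

The spin at $v$ flips at rate $e^{-\sigma_vh_v}/(2\cosh h_v)$. Along the path, the numerators multiply to $\sqrt{\pi(-)/\pi(+)}$. This number is the same for $\pi$ and $\pi^0$, since $U(+)=U(-)=0$.

By (4.1), the fields of the two chains agree throughout a block unless that block's spin sum has absolute value at most $3\sqrt n$. In that case the fields in the block are $O(n^{-1/2})$ for both chains. Hence each jump contributes a ratio of hyperbolic cosines of size $1+O(1/n)$.

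It remains to compare the total jump rates. Suppose that $|M|\le3\sqrt n$. For either chain, the field in the first block takes one value $h'$ at the plus sites and one value $h''$ at the minus sites, and $h'-h''=O(1/n)$. The total flip rate of the block is
$$\frac n2-\frac n4(\tanh h'-\tanh h'')-\frac M4(\tanh h'+\tanh h'')=\frac n2+O(1).$$
The second block is handled in the same way. The total rates of the two chains therefore always differ by $O(1)$. If $N$ is the number of jumps, we conclude that
$$L\le\exp(CT+CN/n)\quad\text{on }\{X_T=-\},\qquad L=1\quad\text{on }\mathcal A^c .$$

The variable $N$ is dominated by a Poisson variable of mean $2nT$, so $\mathbb E^0e^N\le e^{4nT}$. If $n\ge2C$ and $N>10nT$, then $e^{CN/n}\le e^{N-5nT}$. Splitting according to whether $N\le10nT$ gives
$$\mathbb P(\mathcal A,\ X_T=-)\le e^{11CT}\,\mathbb P^0(\mathcal A,\ X_T=-)+e^{CT-nT}.$$
Since $T=\gamma\log n$ and $\pi^0(-)\ge e^{-O(n)}$, (4.2) shows that the right side is $o(\pi^0(-))$. Thus $\mathbb P(X_T=-)/\pi^0(-)\to1$.

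Finally, $\pi(-)=\pi^0(-)/Z_n$. By (2.3),
$$1-s_+(T)=Z_n\,\frac{\mathbb P(X_T=-)}{\pi^0(-)}\longrightarrow Z .$$
This proves (ii) with $s_0=1-Z$. ∎

Under the dynamics for $\pi^0$, the sum $M_t$ is a birth and death chain on the even integers in $[-n,n]$. Let $\varpi$ be its stationary distribution, and let $\mathbb P_k$ be its law when started from $k$.

**Lemma 6.** *Let $T=\gamma\log n$ with $\gamma\in(\gamma_1,\gamma_2)$.*

(a) *Under $\varpi$, $M/\sqrt n$ converges in law to a distribution with an everywhere positive density. Moreover, $\varpi(k)\ge c/\sqrt n$ for even $k$ with $|k|\le3\sqrt n$.*

(b) *The ratio $\mathbb P_n(M_T=-n)/\varpi(-n)$ is at most 1 and tends to 1.*

(c) *For some $c>0$ and all large $n$,*
$$\mathbb P_n\Bigl(\min_{t\le T/2}M_t\le3\sqrt n,\ M_T=-n\Bigr)\le e^{-n^c}\,\varpi(-n).$$

*Proof.* (a) We have $1\le w(k)\le e^{bk^2/n}$. Also, $\log w(k)\to b(z^+)^2/2$ whenever $k/\sqrt n\to z$. For independent fair spins, $\mathbb Ee^{2bM^2/n}\le(1-4b)^{-1/2}$, so $w(M)$ is uniformly integrable. The central limit theorem now gives the limit law, whose density is proportional to $\exp(-z^2/2+b(z^+)^2/2)$. Stirling's formula gives the lower bound on $\varpi(k)$.

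(b) The upper bound is (2.3) for a single block. For the lower bound we use a hitting time decomposition of the kind employed in [8].

An update in the first block produces a spin of mean $b(M-\sigma_v)^+/n$. The drift of $M$ is therefore $-\lambda M$ when $M\ge2$, where $\lambda:=1-b+b/n$. It is $-M$ when $M\le-2$. The jumps have size 2, and their total rate lies between $n/4$ and $n$.

Let $\tau$ be the hitting time of 0, and let $g(k):=\log(1+k/\sqrt n)$. By Taylor's theorem, the generator applied to $g$ at $k\ge2$ is at most
$$-\frac{\lambda k}{\sqrt n+k}-\frac n{2(\sqrt n+k+2)^2}\le-\frac1{18}.$$
Hence $\mathbb E_k\tau\le18g(k)\le18k/\sqrt n$.

Under $\mathbb P_n$, the process $e^{\lambda t}M_t$ stopped at $\tau$ is a martingale. So $\mathbb E_n[M_t;\tau>t]=ne^{-\lambda t}$. The Markov property and Markov's inequality yield
$$\mathbb P_n(\tau>t+1)\le18\sqrt n\,e^{-\lambda t}.$$
The same argument on the negative side gives $\mathbb P_{-n}(\tau>t+1)\le18\sqrt n\,e^{-t}$. Let $\tau_+$ and $\tau_-$ be independent, with the laws of $\tau$ under $\mathbb P_n$ and $\mathbb P_{-n}$. Since $\gamma>\gamma_1$, we have $\mathbb P(\tau_++\tau_-\le T)\to1$.

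Write $q_t(k,l):=\mathbb P_k(M_t=l)/\varpi(l)$. By reversibility, $q_t$ is symmetric and $q_t(0,0)\ge1$. Every path from $n$ to $-n$ passes through 0. Applying the strong Markov property, then symmetry, and then the strong Markov property again, we get
$$q_T(n,-n)=\mathbb E\bigl[q_{T-\tau_+-\tau_-}(0,0);\ \tau_++\tau_-\le T\bigr]\ge\mathbb P(\tau_++\tau_-\le T).$$
This proves (b).

(c) Let $k$ be the largest even integer not exceeding $3\sqrt n$, and let $\zeta$ be its hitting time. By symmetry of $q_t$ and part (a),
$$q_t(k,-n)\le\frac1{\varpi(k)}\le C\sqrt n\qquad\text{for all }t.$$
By the strong Markov property, the probability in (c) is at most $C\sqrt n\,\varpi(-n)\,\mathbb P_n(\zeta\le T/2)$.

We use the Bernstein inequality for martingales [21]. If a martingale has jumps bounded by $K$ and predictable quadratic variation at most $\Sigma$, then it falls by $a$ from its initial value with probability at most $\exp(-a^2/(2(\Sigma+aK)))$.

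Apply this to $e^{\lambda t}M_t$ stopped at $\zeta\wedge(T/2)$. We may take $K=2e^{\lambda T/2}$ and $\Sigma=3ne^{\lambda T}$. Because $\gamma<\gamma_2$, we have $3\sqrt n\,e^{\lambda T/2}\le n/2$ for large $n$. So on $\{\zeta\le T/2\}$ the martingale falls by at least $n/2$, and
$$\mathbb P_n(\zeta\le T/2)\le\exp\bigl(-n^{1-\gamma\lambda}/32\bigr).$$
Since $\gamma\lambda\to\gamma(1-b)<1$, this proves (c). ∎
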